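\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Failure of $C^1$ Regularity for Sub-Riemannian Length Minimizers via Trust-Region States}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Whether sub-Riemannian length minimizers are continuously differentiable is a long-standing question in geometric control. It is known that minimizers cannot have corners, and recent examples show that they can fail to be of class $C^3$. In this paper, we answer the question in the negative. Given any nonempty, compact, nowhere dense subset of an interval, possibly of positive measure, we construct a $C^\infty$ sub-Riemannian structure of rank two on $\R^{21}$, and two points whose only length minimizer has a discontinuous velocity exactly on that set. The construction rests on two observations. First, a turn through a fixed angle, at an arbitrarily small scale, is optimal under one polynomial integral constraint. Second, a trust region written into the dynamics as an additional state enforces infinitely many such constraints at once.
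\end{abstract}

\section{Introduction}

\IEEEPARstart{T}{he} regularity of length minimizers is one of the central problems of sub-Riemannian geometry \cite{MontgomeryBook,Agrachev,Monti}. By the Pontryagin Maximum Principle, every minimizer is a normal or an abnormal extremal. Normal extremals solve a smooth Hamiltonian system and are therefore smooth. However, Montgomery \cite{Montgomery} discovered minimizers that are not normal, and Liu and Sussmann \cite{LiuSussmann} showed that these are common in rank two. For such curves, the only regularity available a priori is the Lipschitz continuity of the arc-length parameterization.

Much of the subsequent work points toward $C^1$ regularity. Building on \cite{LeonardiMonti}, Hakavuori and Le Donne \cite{HLD} proved that minimizers have no corners, and at every point at least one blow-up of a minimizer is a line \cite{MPV}. Minimizers are $C^1$ for structures of rank two and step at most four \cite{BCJPS}, and for analytic structures in dimension three \cite{BFPR}. For all analytic structures, they are analytic on an open dense set of times \cite{Sussmann}. In the opposite direction, Chitour, Jean, Monti, Rifford, Sacchelli, Sigalotti, and Socionovo \cite{Nonsmooth} found a minimizer that is $C^2$ but not $C^3$ at an endpoint. Minimizers in a natural class around that example are $C^2$ \cite{Socionovo}, and examples with an interior singularity are given in \cite{RSS}. To the best of our knowledge, all the non-smooth minimizers found so far are continuously differentiable, and the following question has remained open: is every length minimizer of a smooth sub-Riemannian manifold of class $C^1$?

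\textit{Statement of contributions:} We show that the answer is no, already in rank two. Part of our construction resembles a device used by Bonalli, Lew, and Pavone \cite{BLP} to analyze sequential convex programming. They confine each subproblem to an $L^2$ trust region around a reference trajectory, and they rewrite this constraint as an additional state, which integrates the squared deviation and carries its own multiplier. We make a state of this kind part of the geometry, with prescribed final value zero. A competing curve can then deviate from the reference only by moving backward, which costs length. We measure the deviation through a chain of integrators, so that the radius of the resulting trust region is a high power of this cost. Inside the trust region, each piece of the reference curve can be certified with its own multiplier, and these multipliers need not be bounded.

Specifically, our contributions are as follows: (1) We prove that a planar curve that turns through a fixed angle at a small scale $h$ is shortest under an integral constraint, whose integrand becomes uniformly smooth after multiplication by $h^4$. (2) We build vector fields that enforce infinitely many of these constraints, up to errors that cost more length than they save. (3) We obtain a minimizer whose velocity is discontinuous on a prescribed nowhere dense compact set. This minimizer is unique, so some pairs of points are not joined by any $C^1$ minimizer. (4) We extend the result to every rank greater than two and to equiregular structures.

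Several ingredients are classical. Rigidity produced by a squared coordinate goes back to \cite{Montgomery,LiuSussmann} and also underlies \cite{Nonsmooth}. A square placed at the end of a chain of integrators is the model of the quadratic obstructions to controllability studied in \cite{BM}. Our elementary turn is a truncated heteroclinic geodesic of the type studied in jet spaces \cite{BDM}, and we calibrate it as in the theory of phase transitions \cite{Modica}.

Our result has two limitations. First, the vector fields are $C^\infty$ but not analytic, so the question is not decided for analytic structures or Carnot groups. Second, we disprove the continuity of the velocity, not its existence at every time.

\textit{Organization:} Section \ref{sec:form} fixes the notation and states the main result. Section \ref{sec:single} treats a single turn under an integral constraint. Section \ref{sec:many} replaces the constraints by dynamics and proves the main result. Section \ref{sec:ext} gives extensions, and Section \ref{sec:concl} lists open questions. Routine estimates are proved in the Appendix.

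\section{Problem Formulation}\label{sec:form}

Let $X_1,X_2$ be smooth, pointwise independent vector fields on $\R^n$. They are \emph{bracket generating} if, together with their iterated Lie brackets, they span $\R^n$ at every point. Declaring them orthonormal defines a sub-Riemannian structure of rank two, whose \emph{length minimizers} are the solutions of the Optimal Control Problem (OCP)
\[
\begin{cases}
\displaystyle \min_{u\in L^1([0,1];\R^2)}\ \int_0^1 |u(t)|\,\dd t\\[2pt]
\dot\xi(t)=u_1(t)X_1(\xi(t))+u_2(t)X_2(\xi(t)),\quad\text{a.e. }t\in[0,1]\\
\xi(0)=\xi^0,\quad \xi(1)=\xi^1 .
\end{cases}
\]
Trajectories of these dynamics are called \emph{horizontal}. Every horizontal curve can be reparameterized by arc length, and regularity always refers to this parameterization. We write $a^-\triangleq\max\{-a,0\}$. Along a curve, $\int\varphi\,\dd x$ stands for $\int\varphi\,\dot x\,\dd t$.

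\begin{thm}[A minimizer that is not $C^1$]\label{thm:main}
Let $S\subset(0,1)$ be nonempty, compact, and nowhere dense. There exist pointwise independent, bracket-generating $C^\infty$ vector fields $X_1,X_2$ on $\R^{21}$, and a horizontal curve $\gamma:[0,1]\to\R^{21}$ parameterized by its first coordinate, such that:
\begin{enumerate}
\item[R1] Up to reparameterization, $\gamma$ is the unique length minimizer from $\gamma(0)$ to $\gamma(1)$.
\item[R2] The curve $\gamma$ is $C^\infty$ on $[0,1]\setminus S$.
\item[R3] There is an angle $\vartheta\in(0,\pi/2)$ with the following property. Every point of $S$ is a limit of points of $[0,1]\setminus S$ at which the unit tangent of $\gamma$ is $X_1$, and also of points at which it is $\cos\vartheta\,X_1+\sin\vartheta\,X_2$.
\end{enumerate}
In particular, the arc-length parameterization of $\gamma$ is not $C^1$ near any point of $\gamma(S)$.
\end{thm}

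\begin{rmk}
Taking $S=\{1/2\}$ gives a single interior discontinuity of the velocity. Taking a Cantor set of positive measure gives discontinuities on a set of times of positive measure. There is no conflict with \cite{HLD,MPV}, because each turn of $\gamma$ is much smaller than its distance from $S$.
\end{rmk}

\section{Optimality of a Single Turn under an Integral Constraint}\label{sec:single}

We first work in the Euclidean plane. The goal is a graph that rises by about $2h$, with a maximal slope independent of $h$, and that is shortest among nearby curves with the same value of an integral $\int V\,\dd x$. It is essential that $V$ be polynomial in $y$ and, up to a fixed power of $h$, vary slowly in $x$. This is what will allow us to sum infinitely many such integrands into one smooth function.

\subsection{Design of the Subproblem}

Fix $r\in(0,1)$ and $\eps\in(0,1/20]$, and let $h>0$ be small. In this section, $O(\cdot)$ refers to $h\to0$ with $r$ and $\eps$ fixed. Choose even smooth functions $\chi,\varphi,\tilde\varphi:\R\to[0,1]$, independent of $h$, such that
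\begin{align*}
&\varphi=1\ \text{ for }|x|\le r, &&\varphi=0\ \text{ for }|x|\ge2r,\\
&\chi=1\ \text{ for }|x|\le 2r, &&\chi=0\ \text{ for }|x|\ge3r,\\
&\varphi+\tilde\varphi=1\ \text{ for }|x|\le 3r, &&\tilde\varphi=0\ \text{ for }|x|\ge4r .
\end{align*}
We also require $|\varphi'|\le C_r\varphi^{7/8}$ and $|\tilde\varphi'|\le C_r\tilde\varphi^{7/8}$. The usual cut-off functions built from $e^{-1/s}$ have this property. Define
\[
W(y)\triangleq\eps\Big(1-\frac{y^2}{h^2}\Big)^2,\qquad
g(y)\triangleq\begin{cases}\sqrt{W(y)(2-W(y))},&|y|\le h\\ 0,&|y|>h,\end{cases}
\qquad \Gamma(y)\triangleq\int_0^yg,
\]
and $R(x,y)\triangleq\sqrt{1-\chi(x)^2g(y)^2}$. Then $(R,\chi g)$ is a unit vector, $0\le g\le\sqrt{2\eps}$, and $R\ge1-\eps$. The \emph{turn} is the graph of the solution $f$ of
\begin{equation}\label{eq:ode}
f'(x)=\frac{\chi(x)\,g(f(x))}{R(x,f(x))},\qquad f(0)=0 .
\end{equation}
Its unit tangent is $(R,\chi g)$. At the origin, this tangent makes with the $x$-axis the angle $\vartheta\triangleq\arccos(1-\eps)$, which does not depend on $h$. The \emph{excess} of the turn is
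\[
E\triangleq\int_\R\Big(\sqrt{1+f'(x)^2}-1\Big)\,\dd x .
\]
Finally, let $\kappa\triangleq C_1\eps/h^2$, where $C_1$ is the constant of Lemma \ref{lem:est} below, and set
\begin{gather}
\Psi(x,y)\triangleq\chi'(x)\Gamma(y)+1-R(x,y),\qquad m(x)\triangleq f(x)-\frac{\Psi_y(x,f(x))}{2\kappa},\notag\\
V(x,y)\triangleq\varphi(x)W(y)+\tilde\varphi(x)\,\kappa\,(y-m(x))^2 .\label{eq:V}
\end{gather}
The function $V$ is nonnegative and vanishes for $|x|\ge4r$. It is a double well near $x=0$. Farther away it is a convex quadratic which, up to a function of $x$, majorizes $\Psi$ and touches it along the turn. The proof of the next lemma is in the Appendix.

\begin{lmm}[Basic estimates]\label{lem:est}
There are absolute constants $C_1,C_2\ge1$ such that, for all sufficiently small $h$:
\begin{enumerate}
\item[(a)] The function $f$ is smooth, odd, nondecreasing, and constant on each side of $[-3r,3r]$. Moreover, $|f|<h$ and $0<E\le2\sqrt\eps\,h$.
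\item[(b)] On $\{|x|\ge r\}$, the functions $1-(f/h)^2$, $(f/h)'$, and $m-f$, as well as each of their derivatives, are $O(h^n)$ for every $n$.
\item[(c)] For every $x$, the function $y\mapsto V(x,y)-\Psi(x,y)$ attains its minimum at $y=f(x)$.
\item[(d)] We have $|\Psi|\le2\eps$ and $\int_\R V(x,f(x))\,\dd x\le E+\sqrt\eps\,h$.
\item[(e)] For $|y|\le3$, we have $|\nabla V|\le C_2\,\eps^{1/4}h^{-1}(1+V)$.
\end{enumerate}
\end{lmm}

By (b), $h^4V$ is a polynomial in $y$ of degree at most four, and its coefficients are $O(1)$ in $C^k(\R)$ for every $k$. From now on, we fix
\begin{equation}\label{eq:eps}
\eps\triangleq\min\big\{1/20,\ (480\,C_2)^{-4/3}\big\}.
\end{equation}

\subsection{Optimality Analysis}

Let $Z\triangleq[-7r,7r]$. Consider a unit-speed Lipschitz curve $(x,y):[0,T]\to\R\times[-3,3]$ with $x(0)<-7r$ and $x(T)>7r$. We measure its excess in $Z$, its backward motion in $Z$, and its violation of the constraint by
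\begin{equation}\label{eq:ebJ}
e\triangleq\int_{\{x(t)\in Z\}}(1-\dot x)\,\dd t,\qquad
b\triangleq\int_{\{x(t)\in Z\}}\dot x^-\,\dd t,\qquad
J\triangleq\int_0^TV(x,y)\,\dot x\,\dd t-\int_\R V(s,f(s))\,\dd s .
\end{equation}

\begin{thm}[Optimality of a single turn]\label{thm:turn}
For all sufficiently small $h$, every such curve satisfies
\begin{equation}\label{eq:turn}
e-E\ \ge\ b-\min\{E,|J|\}.
\end{equation}
If in addition $x$ is nondecreasing, $J=0$, and $e=E$, then $y=f(x)$ whenever $x\in Z$.
\end{thm}

Inequality \eqref{eq:turn} says that a competitor can be shorter than the turn only by violating the constraint, and that it always pays for moving backward.

\subsection{Proof of the Optimality Result}

Since $1-\dot x\ge2\dot x^-$, we have $e\ge2b$. If $e\ge2E$, then $e-E\ge e/2\ge b$, and \eqref{eq:turn} holds. We therefore assume that $e<2E$. As $e-E\ge b-E$, it suffices to prove that either $J\ge E$ or $e-E\ge b-J$. Let $M$ be the maximum of $V$ along the curve. We distinguish two cases.

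\subsubsection{Curves Reaching Large Values of $V$}

Assume that $M>1/4$. By Lemma \ref{lem:est}(e), the rate of change of $V$ along the curve is at most $5C_2\eps^{1/4}M/h$. Since $V$ vanishes at $t=0$, we have $V\ge M/2$ on a time interval of length $h/(10C_2\eps^{1/4})$. Using $e<4\sqrt\eps\,h$ and \eqref{eq:eps}, we obtain
\[
\int_0^TV\dot x\,\dd t=\int_0^TV\,\dd t-\int_0^TV(1-\dot x)\,\dd t
\ \ge\ Mh\Big(\frac1{20C_2\eps^{1/4}}-4\sqrt\eps\Big)\ \ge\ 5\sqrt\eps\,h .
\]
Items (a) and (d) of Lemma \ref{lem:est} now give $J\ge2\sqrt\eps\,h\ge E$.

\subsubsection{Calibration of the Remaining Curves}

Assume that $M\le1/4$. Set
\[
\mu(x)\triangleq(V-\Psi)(x,f(x)),\qquad D(x,y)\triangleq V(x,y)-\Psi(x,y)-\mu(x).
\]
By Lemma \ref{lem:est}(c), $D\ge0$. From the definition of $\Psi$, almost everywhere along the curve,
\begin{equation}\label{eq:calib}
1-\dot x+V\dot x-\mu(x)\dot x-\frac{\dd}{\dd t}\big(\chi(x)\Gamma(y)\big)=\big(1-R\dot x-\chi g\,\dot y\big)+D\dot x .
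\end{equation}
We integrate over $\{x(t)\in Z\}$. The functions $V$, $\mu$, and $\chi$ vanish for $|x|\ge4r$, so the left-hand side integrates to $e+\int V\,\dd x-\int_\R\mu$. Along the turn itself, the right-hand side of \eqref{eq:calib} is zero. Subtracting the two resulting identities gives
\begin{equation}\label{eq:calib2}
e+J-E=\int_{\{x(t)\in Z\}}\Big(\big(1-R\dot x-\chi g\,\dot y\big)+D\dot x\Big)\,\dd t .
\end{equation}
Where $\dot x\ge0$, both terms of the integrand are nonnegative. Where $\dot x<0$, we use $D\le M+4\eps$, which follows from Lemma \ref{lem:est}(d) and $V\ge0$. The integrand is then at least
\[
1-\sqrt{2\eps}+(R-D)|\dot x|\ \ge\ \tfrac12+\big(\tfrac34-5\eps\big)|\dot x|\ \ge\ |\dot x| .
\]
Hence $e+J-E\ge b$, which proves \eqref{eq:turn}.

\subsubsection{The Equality Case}

Assume that $x$ is nondecreasing, $J=0$, and $e=E$. Then $e<2E$ and $J<E$, so we are in the second case, and both terms of the integrand in \eqref{eq:calib2} vanish almost everywhere. Thus $(\dot x,\dot y)=(R,\chi g)$, and on $Z$ the curve is the graph of a solution of the differential equation in \eqref{eq:ode}. Moreover, $D=0$ along this graph. Since $D(3r,y)=\kappa(y-f(3r))^2$, the graph meets the turn at $x=3r$. The function $g$ is Lipschitz, so the two solutions coincide. \qed

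\section{Optimality of Infinitely Many Turns without Integral Constraints}\label{sec:many}

We now place infinitely many turns along one graph. A single state $w$ accumulates all the constraint integrals. This alone is not enough, because a competitor could violate the constraint at one turn and compensate at another. We prevent such exchanges by confining $w$ to a trust region on both sides of each turn.

\subsection{A Trust Region Enforced by the Dynamics}

\begin{lmm}[Radius of the trust region]\label{lem:trust}
Let $x:[0,T]\to\R$ be Lipschitz and let $I:[0,T]\to\R^2$ be bounded and measurable. Let $P_1,\dots,P_8:[0,T]\to\R^2$ solve
\[
\dot P_1=I\dot x,\qquad \dot P_{i+1}=P_i\dot x\quad(1\le i\le7),\qquad P_i(0)=0\quad(1\le i\le8).
\]
Assume that $\int_0^T|P_8|^2\dot x\,\dd t=0$, and set $b\triangleq\int_0^T\dot x^-\dd t$. Then, for an absolute constant $C$,
\[
\sup|P_i|\le C\,b^{\,i}\sup|I|,\qquad i=1,\dots,8 .
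\]
\end{lmm}

\begin{proof}
Let $N_0\triangleq\sup|I|$ and $N_i\triangleq\sup|P_i|$. We take the total variation $\tau=\int_0^t|\dot x|$ as the new time. Then $x'=\pm1$ almost everywhere, the set $\{x'=-1\}$ has measure $b$, we have $P_{i+1}'=P_ix'$, and $P_i$ is $N_{i-1}$-Lipschitz. We extend the data to $\tau<0$ by $x'=1$ and $P_i=0$.

The assumption gives
\[
\int|P_8|^2\,\dd\tau=2\int_{\{x'=-1\}}|P_8|^2\,\dd\tau\le2bN_8^2 .
\]
If $b=0$, then $P_8\equiv0$, and by differentiation all the $P_i$ vanish. Let $b>0$. If $N_8>0$, then $|P_8|\ge N_8/2$ on an interval of length $N_8/(2N_7)$, so $N_8^3/(8N_7)\le2bN_8^2$. In all cases, $N_8\le16\,bN_7$.

We continue by downward induction, as in the Landau--Kolmogorov inequalities. Assume that $N_{i+1}\le\lambda bN_i$ for some $\lambda\ge1$ and $1\le i\le7$, and let $\ell\triangleq8\lambda b$. On any interval $[\tau-\ell,\tau]$, the increment of $x$ is at least $\ell-2b\ge\ell/2$. Moreover,
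\[
\Big|P_{i+1}(\tau)-P_{i+1}(\tau-\ell)-P_i(\tau)\big(x(\tau)-x(\tau-\ell)\big)\Big|\le\tfrac12N_{i-1}\ell^2 .
\]
Therefore $N_i\le4N_{i+1}/\ell+\ell N_{i-1}\le N_i/2+8\lambda bN_{i-1}$, that is, $N_i\le16\lambda bN_{i-1}$. We conclude that $N_i\le16^{9-i}\,bN_{i-1}$ for $i=1,\dots,8$, and the claim follows.
\end{proof}

\subsection{Design of the Vector Fields}

\subsubsection{The Reference Graph}

Since $S$ is compact and nowhere dense, we can choose distinct points $c_j\in(0,1)\setminus S$, $j\ge1$, such that $\operatorname{dist}(c_j,S)\to0$ and every point of $S$ is a cluster point of $(c_j)$. Choose $r_j>0$ so that the intervals $Z_j\triangleq[c_j-7r_j,c_j+7r_j]$ are pairwise disjoint and contained in $(0,1)\setminus S$. Then $r_j\to0$, and the $Z_j$ accumulate only on $S$.

Let $h_j\in(0,2^{-j-1}]$ be so small that Lemma \ref{lem:est} and Theorem \ref{thm:turn} apply with $(r,h)=(r_j,h_j)$. Two more smallness conditions, $(A_1)$ and $(A_2)$, are imposed below. We denote by $f_j,\varphi_j,V_j,W_j,g_j,E_j$ the objects of Section \ref{sec:single}, translated in $x$ so as to be centered at $c_j$. Define
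\[
F(x)\triangleq\int_0^x\sum_jf_j'(s)\,\dd s,\qquad y_j\triangleq F(c_j).
\]
Then $F$ is Lipschitz, $0\le F\le1$, and $F=y_j+f_j$ on $Z_j$. The graph of $F$ over $[0,1]$ has length
\[
L\triangleq1+\sum_jE_j\le2 .
\]

\subsubsection{The Constraint State and Its Deviation}

Let $\psi_j$ be a smooth function, independent of $h_j$, that equals $1$ for $5r_j\le|x-c_j|\le6r_j$ and is supported in $\{4r_j\le|x-c_j|\le7r_j\}$. Set
\[
A(x,y)\triangleq\sum_jh_j^5\,V_j(x,y-y_j),\qquad
\bar w(x)\triangleq\int_0^xA(s,F(s))\,\dd s,\qquad
B(x,w)\triangleq\sum_jh_j\,\psi_j(x)\big(w-\bar w(x)\big).
\]
By Lemma \ref{lem:est}(a) and (d), $0\le\bar w\le1$. The function $\bar w$ is constant on each of the two intervals that make up $\{4r_j\le|x-c_j|\le7r_j\}$, so each term of $B$ is smooth.

\subsubsection{A Polynomial Relation along the Graph}

The functions $A$ and $B$ will vanish to infinite order above $S$, so they cannot give the bracket-generating condition there. To restore it, we need a function that vanishes along the reference curve but not to infinite order. We obtain one from the equations of the turn. On the support of $\varphi_j$, we have $f_j'=g_j(f_j)/(1-W_j(f_j))$ and $g_j^2=W_j(2-W_j)$. Hence
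\begin{equation}\label{eq:EL}
\frac{\dd}{\dd x}\,g_j(f_j)=W_j'(f_j),\qquad g_j(f_j)^2=W_j(f_j)\big(2-W_j(f_j)\big).
\end{equation}
Define the following functions of $x$:
\begin{gather*}
a\triangleq\sum_jh_j\varphi_j,\qquad \bar y\triangleq F-\sum_j\varphi_jf_j,\qquad \bar\sigma\triangleq\sum_jh_j^4\varphi_j\,g_j(f_j),\\
\rho_1\triangleq\sum_jh_j^4\Big(\varphi_j'\,g_j(f_j)+(\varphi_j-\varphi_j^3)\,W_j'(f_j)\Big),\qquad
\rho_2\triangleq\sum_jh_j^8\,(\varphi_j^2-\varphi_j^8)\,g_j(f_j)^2 ,
\end{gather*}
and then
\[
U(x,y)\triangleq\eps\big(a(x)^2-(y-\bar y(x))^2\big)^2,\qquad
Q(x,y,\sigma)\triangleq\sigma^2-U(x,y)\big(2a(x)^4-U(x,y)\big)-\rho_2(x).
\]
Along the graph of $F$ over $Z_j$, we have $y-\bar y=\varphi_jf_j$, so that $U=h_j^4\varphi_j^4W_j(f_j)$ and $U_y=h_j^4\varphi_j^3W_j'(f_j)$. Outside the $Z_j$, both $U$ and $U_y$ vanish along the graph. By \eqref{eq:EL}, it follows that
\begin{equation}\label{eq:rel}
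\bar\sigma(x)=\int_0^x\big(U_y(s,F(s))+\rho_1(s)\big)\,\dd s,\qquad Q\big(x,F(x),\bar\sigma(x)\big)=0 .
\end{equation}

\subsubsection{Smoothness of the Coefficients}

Consider the series that define $a$, $\rho_1$, $\rho_2$, and $\bar y'=\sum_j((1-\varphi_j)f_j)'$, together with those for the coefficients of $A$ and $B$ as polynomials in $y$ and $w$. In each series, the $j$-th term is smooth and supported in $Z_j$. For fixed $r_j$ and every $k$, its $C^k$ norm is $O(h_j)$. This is clear for $a$ and $B$. For $A$, it follows from the bound on $h^4V$ stated after Lemma \ref{lem:est}. For $\rho_1$, $\rho_2$, and $\bar y'$, it follows from Lemma \ref{lem:est}(b), because the terms vanish for $|x-c_j|\le r_j$.

These bounds are uniform with respect to the values of $y_j$ and $\bar w$ in $[0,1]$. We may thus choose each $h_j$, independently of the others, so that:
\begin{itemize}
\item[$(A_1)$] In each of the above series, the $j$-th term has $C^j$ norm at most $2^{-j}$.
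\end{itemize}
Under $(A_1)$, the functions $A$, $B$, $U$, $\rho_1$, and $Q$ are $C^\infty$. On any bounded set, they and $U_y$ are bounded by a constant that does not depend on the choice of the $h_j$.

\subsubsection{The Dynamics}

On $\R^{21}$, we use coordinates $(x,y,\sigma,w,p_1,\dots,p_8,q_1,\dots,q_8,z)$, and we define $X_1,X_2$ through the control system
\begin{equation}\label{eq:sys}
\begin{cases}
\dot x=u_1,\qquad \dot y=u_2\\
\dot\sigma=\big(U_y(x,y)+\rho_1(x)\big)u_1,\qquad \dot w=\big(A(x,y)+q_1^8\big)u_1\\
\dot p_1=\big(B(x,w)+q_1^9\big)u_1,\qquad \dot q_1=Q(x,y,\sigma)\,u_1\\
\dot p_{i+1}=p_iu_1,\qquad \dot q_{i+1}=q_iu_1,\qquad i=1,\dots,7\\
\dot z=(p_8^2+q_8^2)\,u_1 .
\end{cases}
\end{equation}
In particular, $X_2=\partial_y$. The length of a horizontal curve is the Euclidean length of its projection $(x,y)$, and this projection determines the curve once the initial point is given. The state $z$ is the trust-region state. Our candidate minimizer is
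\[
\gamma(x)\triangleq\big(x,F(x),\bar\sigma(x),\bar w(x),0,\dots,0\big),\qquad x\in[0,1].
\]
It starts at the origin, it is horizontal by \eqref{eq:rel} and the definition of $\bar w$, and its length is $L$.

\begin{lmm}[Bracket-generating condition]\label{lem:bracket}
The vector fields $X_1,X_2$ are bracket generating on $\R^{21}$.
\end{lmm}

\begin{proof}
Let $\mathcal L$ be the $C^\infty$-module generated by $X_1,X_2$ and their iterated brackets. It is closed under brackets and has the same pointwise span as its generators. It therefore suffices to show that $\mathcal L$ contains all the coordinate fields. Bracketing $X_1$ with a coordinate field differentiates the coefficients of $X_1$.

As polynomials in $y$, the functions $U_y$, $A$, and $Q$ have degree $3$, at most $4$, and $8$, respectively. The leading coefficients of $U_y$ and $Q$ are $4\eps$ and $\eps^2$. Eight brackets of $X_1$ with $\partial_y$ thus give $\partial_{q_1}\in\mathcal L$. Nine brackets with $\partial_{q_1}$ give $\partial_{p_1}\in\mathcal L$, and eight then give $\partial_w\in\mathcal L$.

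Modulo $\partial_w$ and $\partial_{p_1}$, we have $[\partial_{p_i},X_1]=\partial_{p_{i+1}}$ and $[\partial_{q_i},X_1]=\partial_{q_{i+1}}$ for $i\le7$. Hence all the $\partial_{p_i}$ and $\partial_{q_i}$ belong to $\mathcal L$, and so does $[\partial_{p_8},[\partial_{p_8},X_1]]=2\partial_z$. Three brackets of $X_1$ with $\partial_y$ give $24\eps\,\partial_\sigma$ modulo $\partial_w$ and $\partial_{q_1}$. Finally, $X_1$ itself gives $\partial_x$.
\end{proof}

\subsection{Proof of the Main Result}

We prove Theorem \ref{thm:main} in three steps. We first use the trust region to bound the violation of each constraint, then compare lengths, and finally check R2 and R3.

Let $\xi:[0,T]\to\R^{21}$ be a horizontal curve from $\gamma(0)$ to $\gamma(1)$, parameterized by arc length, with $T\le L$. We must show that $\xi$ is a reparameterization of $\gamma$. Let
\[
b\triangleq\int_0^T\dot x^-\,\dd t\le2
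\]
be its total backward motion. Since $T\le2$, we have $|x|,|y|\le2$ and $|y-y_j|\le3$ along $\xi$. Theorem \ref{thm:turn} therefore applies to $(x-c_j,y-y_j)$ for every $j$. We denote the corresponding quantities \eqref{eq:ebJ} by $e_j$, $b_j$, and $J_j$.

\subsubsection{Violation of the Constraints}

By \eqref{eq:sys} and $(A_1)$, the quantities $\sigma$, $Q$, $q_1$, $w$, and $B+q_1^9$ are, in this order, bounded along $\xi$ by absolute constants. Since $z(0)=z(T)=0$, Lemma \ref{lem:trust} applies with $P_i=(p_i,q_i)$ and $I=(B+q_1^9,Q)$. It gives an absolute constant $C_3$ such that
\begin{equation}\label{eq:small}
|q_1|\le C_3\,b,\qquad |p_8|\le C_3\,b^8\qquad\text{on }[0,T].
\end{equation}

Let $\zeta_j:\R\to[0,1]$ be a smooth function, independent of $h_j$, that equals $1$ for $|x-c_j|\le5r_j$ and $0$ for $|x-c_j|\ge6r_j$. Since $x(0)=0$ and $x(T)=1$, no boundary terms appear in the following integrations by parts along $\xi$. From $\zeta_jA=h_j^5V_j(x,y-y_j)$ and the definition of $\bar w$, we get
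\[
h_j^5J_j=\int\zeta_j(x)\,\dd\big(w-\bar w(x)\big)-\int\zeta_j\,q_1^8\,\dd x
=-\int\zeta_j'\,(w-\bar w)\,\dd x-\int\zeta_j\,q_1^8\,\dd x .
\]
On the support of $\zeta_j'$, we have $B=h_j(w-\bar w)$. Therefore
\[
h_j\int\zeta_j'\,(w-\bar w)\,\dd x=\int\zeta_j'\,\dd p_1-\int\zeta_j'\,q_1^9\,\dd x .
\]
Since $p_i\,\dd x=\dd p_{i+1}$ for $i\le7$, eight more integrations by parts give
\[
\int\zeta_j'\,\dd p_1=\int\zeta_j^{(9)}\,p_8\,\dd x .
\]
Combining these identities with \eqref{eq:small}, $T\le2$, and $b\le2$, we obtain
\begin{equation}\label{eq:J}
|J_j|\le\Lambda_j\,h_j^{-6}\,b^8 .
\end{equation}
Here $\Lambda_j$ depends only on $\zeta_j$, and neither on $\xi$ nor on any of the $h_i$. We may thus impose our last condition:
\begin{itemize}
\item[$(A_2)$] For every $j\ge1$, $(\Lambda_jh_j)^{1/8}\le2^{-j-1}$.
\end{itemize}

\subsubsection{Comparison of Lengths and Uniqueness}

By $E_j\le h_j$, \eqref{eq:J}, and $(A_2)$,
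\[
\min\{E_j,|J_j|\}\le E_j^{7/8}\,|J_j|^{1/8}\le(\Lambda_jh_j)^{1/8}\,b\le2^{-j-1}\,b .
\]
Let $e_0$ and $b_0$ be the integrals of $1-\dot x$ and $\dot x^-$ over the times at which $x\notin\bigcup_jZ_j$. Then $e_0\ge b_0$ and $b=\sum_{j\ge0}b_j$. Since $x(T)-x(0)=1$, we also have $T=1+\sum_{j\ge0}e_j$. Theorem \ref{thm:turn} yields
\begin{equation}\label{eq:final}
T-L=e_0+\sum_{j\ge1}(e_j-E_j)\ \ge\ \sum_{j\ge0}b_j-\sum_{j\ge1}2^{-j-1}b\ =\ \frac b2 .
\end{equation}
As $T\le L$, we conclude that $T=L$ and $b=0$. In particular, $\gamma$ is a length minimizer.

Since $b=0$, the coordinate $x$ is nondecreasing, and \eqref{eq:J} gives $J_j=0$. By \eqref{eq:turn}, $e_j\ge E_j$ for every $j\ge1$. The identity in \eqref{eq:final} then forces $e_0=0$ and $e_j=E_j$. By the equality case of Theorem \ref{thm:turn}, $y=F(x)$ whenever $x\in Z_j$. At almost every other time, $(\dot x,\dot y)=(1,0)$. Hence the projection of $\xi$ is the graph of a Lipschitz function that vanishes at $0$ and has derivative $F'$ almost everywhere. This function is $F$, so $\xi$ is a reparameterization of $\gamma$. This proves R1.

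\subsubsection{Discontinuity of the Velocity and Conclusion}

Every point of $[0,1]\setminus S$ has a neighborhood that meets only finitely many of the $Z_j$. The functions $F$, $\bar\sigma$, and $\bar w$ are smooth there, which proves R2. The unit tangent of $\gamma$ is $\cos\vartheta\,X_1+\sin\vartheta\,X_2$ at $x=c_j$, and it is $X_1$ at $x=c_j+4r_j$. Both sequences cluster at every point of $S$, which proves R3. Together with Lemma \ref{lem:bracket}, this completes the proof. \qed

\begin{rmk}
On $Z_j$, the proof uses the multiplier $h_j^{-5}$ for the state $w$, and these multipliers diverge. The curve $\gamma$ is not a normal extremal, since it is not smooth. It has the constant abnormal lift $\dd z$, in which only the multiplier of the trust-region state is nonzero. This is the analogue of the degenerate limit that is excluded by the qualification condition in the convergence theorem of \cite{BLP}.
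\end{rmk}

\section{Extension to Higher Rank and Equiregular Structures}\label{sec:ext}

A structure is \emph{equiregular} if, for every $k$, the span of the brackets of length at most $k$ has constant dimension. The loss of regularity does not depend on the failure of this property.

\begin{cor}
For every $k\ge2$, there is a smooth equiregular sub-Riemannian manifold of rank $k$ containing two points whose unique length minimizer is not $C^1$.
\end{cor}

\begin{proof}
Fix $s\in S$. We use the lifting theorem \cite{RothschildStein}, in the form given in \cite[Sec.~2.4]{Jean}. It provides $d\ge0$, a neighborhood $\mathcal O$ of $(\gamma(s),0)$ in $\R^{21}\times\R^d$, and smooth bracket-generating fields $\tilde X_1,\tilde X_2$ on $\mathcal O$ that project onto $X_1,X_2$ and define an equiregular structure.

Lift a short subarc of $\gamma$, containing $\gamma(s)$ in its interior, to a horizontal curve in $\mathcal O$ through $(\gamma(s),0)$. By R1, this subarc is the unique minimizer between its endpoints. The projection preserves controls and lengths, so the lift is also a unique minimizer, and its control is discontinuous. This settles the case $k=2$. For $k>2$, take the product with the Euclidean space $\R^{k-2}$ and keep the new coordinates constant.
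\end{proof}

\section{Conclusion and Perspectives}\label{sec:concl}

We have shown that length minimizers of smooth sub-Riemannian structures need not be $C^1$, even when they are unique and the rank is two. The velocity can be discontinuous on any nowhere dense compact set of interior points. The proof certifies each turn of the curve separately, and it uses a trust-region state to prevent competitors from trading errors between turns.

Three questions remain. The first is whether $C^1$ regularity holds for analytic structures, where our cut-off functions are not available. The second is whether a minimizer can fail to be differentiable at some time, which would require turns whose size is comparable to their distance from the singular point. The third is to find the smallest dimension and step in which $C^1$ regularity fails. We have not tried to optimize either, and by \cite{BCJPS} the step is at least five in rank two.

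\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:est}]
Write $Y\triangleq y/h$, so that $g=(1-Y^2)\sqrt{\eps(2-W)}$ for $|Y|\le1$. Below, $C$ denotes an absolute constant.

(a) The function $g$ is even and Lipschitz. It vanishes at $\pm h$, and it is smooth and positive in between. Hence \eqref{eq:ode} has a unique global solution, which is smooth, odd, and nondecreasing, and satisfies $|f|<h$. This solution is locally constant where $\chi=0$. Moreover, $0\le f'\le f'(0)=\tan\vartheta\le2\sqrt\eps$. Thus $0<E\le\frac12\int(f')^2\le2\sqrt\eps\,h$.

(b) The function $\hat f\triangleq f/h$ solves $\hat f'=h^{-1}(1-\hat f^2)\,\alpha(x,\hat f)$. Here $\alpha$ is smooth on $\R\times[-1,1]$, nonnegative, independent of $h$, and at least $\sqrt\eps$ for $|x|\le2r$. By comparison, $|\hat f|\ge\tanh(\sqrt\eps\,r/h)$ for $|x|\ge r$, so $1-\hat f^2$ is exponentially small there.

Consider the finite sums $(1-\hat f^2)\sum_kh^k\alpha_k(x,\hat f)$, where $k\in\mathbb Z$ and the $\alpha_k$ are smooth, independent of $h$, and bounded together with each of their derivatives. This class is closed under differentiation. It contains $1-\hat f^2$ and $\hat f'$. It also contains $m-f$, because $\Psi_y=\chi'g+\chi^2gg'/R$. The claim follows.

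(c) The function $g$ is $C\sqrt\eps/h$-Lipschitz. The function $g^2$ is $C^1$, and its derivative is bounded by $C\eps/h$ and is $C\eps/h^2$-Lipschitz. Since $R\ge1-\eps$, the derivative $\Psi_y$ is Lipschitz in $y$ with constant
\[
C\eps/h^2+C\sqrt\eps\,|\chi'|/h\ \le\ C_1\eps/h^2=\kappa ,
\]
for an absolute constant $C_1$ and small $h$. Hence $y\mapsto\kappa(y-m(x))^2-\Psi(x,y)$ is convex. By the choice of $m$, its derivative vanishes at $y=f(x)$, so it is minimal there.

For $|x|\le2r$, the function $y\mapsto W(y)-\Psi(x,y)$ is zero on $[-h,h]$ and nonnegative elsewhere, so it is also minimal at $y=f(x)$. For $|x|\le3r$, $V-\Psi$ is the convex combination of these two functions with weights $\tilde\varphi$ and $\varphi$, and $\varphi=0$ when $|x|\ge2r$. For $|x|\ge3r$, we have $\Psi=0$, $m=f$, and $V=\tilde\varphi\,\kappa(y-f)^2$. This proves (c).

(d) We have $0\le1-R\le\eps$ and $|\chi'\Gamma|=O(h)$, so $|\Psi|\le2\eps$ for small $h$. On the support of $\varphi$,
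\[
W(f)=1-\frac1{\sqrt{1+(f')^2}}\le\sqrt{1+(f')^2}-1 .
\]
The first term of \eqref{eq:V} therefore contributes at most $E$ to the integral. By (b), the second term contributes $O(h^2)$.

(e) Let $\tilde W\triangleq\kappa(y-m)^2$. From $|Y|\le1+|1-Y^2|^{1/2}$, we get
\[
|W'|\le\frac4h\big(\eps^{1/2}W^{1/2}+\eps^{1/4}W^{3/4}\big)\le\frac{8\eps^{1/4}}h(1+W).
\]
Also, $|\tilde W_y|\le\sqrt\kappa\,(1+\tilde W)$. Hence $|V_y|\le(8+\sqrt{C_1})\,\eps^{1/4}h^{-1}(1+V)$.

For $|y|\le3$, both $W$ and $\tilde W$ are $O(h^{-4})$. Therefore
\[
|\varphi'|W\le C_r(\varphi W)^{7/8}W^{1/8}\le O(h^{-1/2})(1+V),
\]
and the same bound holds for $|\tilde\varphi'|\tilde W$. Finally, $\tilde\varphi|\tilde W_x|\le\sqrt\kappa\,|m'|\,(1+V)$, and $m'=O(h)$ on the support of $\tilde\varphi$ by (b). Thus $|V_x|\le\eps^{1/4}h^{-1}(1+V)$ for small $h$, and (e) holds with $C_2=9+\sqrt{C_1}$.
\end{proof}

\end{document}
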